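\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sj}{\mathsf j}
\newcommand{\sd}{\mathsf d}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sA}{\mathsf A}
\newcommand{\bw}{\mathbf w}
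\newcommand{\ba}{\mathbf a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}

\title[$5/3$-L\'evy fluctuations for an exclusion process with energy]{$5/3$-L\'evy fluctuations for an exclusion process with mass and energy conservation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Da Cunha and Sasada proved that, under an asymmetry $N^{-1/2}$, the two normal modes of the exclusion process with energy converge to stochastic Burgers equations when no diagonal coupling vanishes. We determine the fluctuations of a mode whose self-coupling does vanish, under an asymmetry $N^{-\gamma}$, for every $\gamma>\frac13-\delta$, where $\delta>0$ is an absolute constant. The mode is diffusive for $\gamma>\frac13$. At $\gamma=\frac13$ it converges to a Gaussian process whose symbol is given by the two-point function of the Burgers equation. For $\frac13-\delta<\gamma<\frac13$, if it is coupled to a KPZ mode, it converges in the timescale $N^{5/3+\gamma}$ to the Ornstein--Uhlenbeck process associated with a totally skewed $\frac53$-stable generator. This confirms a prediction of nonlinear fluctuating hydrodynamics in that range and gives the exact amplitude. We also show that both self-couplings can vanish at once.
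\end{abstract}

\maketitle

\section{Introduction}

For a one-dimensional system with several conservation laws, nonlinear fluctuating hydrodynamics (NFH) predicts the large-scale behaviour of each normal mode from the second derivatives of the current \cite{vB,Sp,SS}. A mode that is coupled to itself should belong to the KPZ class. A mode without self-coupling can still be driven by the square of another mode. If the latter is KPZ, the former should spread like a $\frac53$-stable law. This is the expected behaviour of the heat peak in a generic anharmonic chain.

Da Cunha and Sasada \cite{DS} introduced the exclusion process with energy (EPE), a lattice gas in which both situations occur. Their main theorem \cite[Theorem 13]{DS} concerns the asymmetry $N^{-1/2}$ and the diffusive timescale. It states that the two modes converge to independent solutions of the stochastic Burgers equation (SBE), under the hypothesis that all the diagonal entries of the coupling matrices are non-zero. They leave open the derivation of the $\frac53$-L\'evy behaviour at the parameters which this hypothesis excludes.

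We study these parameters. For a mode without self-coupling, $N^{-1/2}$ is not the critical asymmetry. The mode remains diffusive for all $\gamma>\frac13$, changes behaviour at $\gamma=\frac13$, and is $\frac53$-L\'evy in an interval of exponents below $\frac13$ (Theorem \ref{thm:main}). The threshold has a simple explanation. Under an asymmetry $\eps$, the second mode crosses a region of size $N$ in a time $N/\eps$, and it feels its own nonlinearity after a time $\eps^{-4}$. The two times agree when $\eps=N^{-1/3}$.

Let us compare this with earlier work. For multi-species exclusion, diffusive and Burgers limits were obtained for $\gamma\ge\frac12$ in \cite{CGMO} and in \cite[Theorems 13 and 14]{DS}, following the method of \cite{GJ}. The threshold $\frac13$, with a crossover to $\frac32$-L\'evy behaviour, was found for the noisy harmonic chain in \cite{BGJ}. Weak perturbations of that chain are treated in \cite{BGJS,GH}. In these works the fractional limit comes from a hierarchy of correlation fields that closes, exactly or asymptotically, at the quadratic level. The exponent $\frac53$ was derived for a charged harmonic chain in \cite{SSS}, by way of a linear Boltzmann equation. To our knowledge, it has not been derived before from the coupling to a KPZ mode.

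Our proof constructs a corrector for the current, as in the fluctuation--dissipation equation of \cite{LY} and its Fock-space version in \cite{CGT}. The corrector solves a resolvent equation for the Burgers generator \cite{GP20} at an almost purely imaginary spectral parameter. The main new estimate, Proposition \ref{prop:LAP}, shows that this solution is bounded and localized. It uses exponential weights in the manner of \cite{CT}, together with the oscillation caused by the difference of the two velocities. We transfer the corrector to the particle system, removing the hard core as in \cite{LQSY}, and obtain Gaussianity by the perturbed test function method \cite{PSV}. Exact results on the KPZ equation \cite{BQS,BCFV,CG} enter only in the last section.

The result falls short of the full prediction, which is $\frac53$-L\'evy behaviour for all $0\le\gamma<\frac13$. Our constant $\delta$ is small, and the range $0\le\gamma\le\frac13-\delta$ remains open. Convergence is proved in the sense of finite-dimensional distributions.

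\subsection*{Outline of the paper}
Section \ref{sec:model} presents the model and the result. Sections \ref{sec:static} and \ref{sec:fock} contain the estimates for the particle system and for the Burgers generator, and Section \ref{sec:lift} connects them. The corrector is built in Section \ref{sec:corrector}. Section \ref{sec:gauss} proves asymptotic Gaussianity and Section \ref{sec:limit} identifies the limit. Appendix \ref{app} exhibits parameters to which the theorem applies.

\subsection*{General notation}
We write $\hat\varphi(k)=\int e^{-ikx}\varphi(x)\,dx$. The symbol $\|\cdot\|$ denotes the $L^2$ norm of the space at hand, and inner products are antilinear on the left. The bond $\{x,x+1\}$ is denoted by $b$. Multiplicative constants $C$ may depend on the model and on the test functions. Exponents $C$ are absolute.

\section{Model and main result}\label{sec:model}

\subsection{The model}
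Fix $\kappa\ge2$ and put $D=\kappa-1$. A configuration is an element $\eta$ of $\{0,\dots,\kappa\}^\Z$. The site $x$ carries a particle of energy $\eta_x$ if $\xi_x:=\mathbf 1_{\eta_x\ge1}$ equals one. There are two kinds of moves across a bond. A particle jumps with its energy to the empty site at rate $D$. A unit of energy passes from a particle at $x$ to a particle at $y$ at rate $(\eta_x-1)(\kappa-\eta_y)$.

Let $c_b(\eta,\eta')$ denote these rates, and write $\sd f=f(\eta')-f(\eta)$. Fix $(\alpha_p,\alpha_e)\ne(0,0)$, and set $\zeta_x=\alpha_p\xi_x+\alpha_e\eta_x$ and $\eps=N^{-\gamma}$. The generator of \cite{DS} is $L=S+\eps A=\sum_b(S_b+\eps A_b)$, where
\[
S_bf=\sum_{\eta'}c_b\,\sd f,\qquad A_bf=\frac12\sum_{\eta'}c_b\,\sd\zeta_{x+1}\,\sd f .
\]
Fix $\rho\in(0,1)$ and $\mathcal E\in(\rho,\kappa\rho)$. The process starts from the product measure $\mu$ under which $\xi_x$ is Bernoulli$(\rho)$ and, given $\xi_x=1$, the variable $\eta_x-1$ is Binomial$(D,(\mathcal E/\rho-1)/D)$. We write $\E$ for its expectation.

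Each $S_b$ is self-adjoint in $L^2(\mu)$, and $S_b\zeta_{x+1}=D(\zeta_x-\zeta_{x+1})$ for any values of $\alpha_p,\alpha_e$ \cite[Section 2]{DS}. It follows that
\begin{equation}\label{eq:Ab}
\E[A_bf]=D\,\E[(\zeta_{x+1}-\zeta_x)f],\qquad \la g,A_bf\ra+\la A_bg,f\ra=\E[A_b(\bar gf)].
\end{equation}
Summing over $b$ gives $L^*=S-\eps A$. We let $\fD(f)=\la f,-Sf\ra$.

\subsection{Normal modes}
By \cite[Theorem 11]{DS}, the Jacobian of the current has distinct real eigenvalues $v_1,v_2$, in either order. The corresponding linear combinations $w^1_x,w^2_x$ of $\xi_x-\rho$ and $\eta_x-\mathcal E$ can be taken orthonormal in $L^2(\mu)$. We write $u=w^1$, $w=w^2$, $\bw=(u,w)$ and $v=v_2-v_1\neq0$.

The current $\sj^i_b=A_bw^i_{x+1}=-A_bw^i_x$ is a symmetric function of the two sites. For $\psi\in\R^2$, let $\E_\psi$ refer to the product measure tilted by $e^{\psi\cdot\bw_x}$ at each site. The symmetric \emph{coupling matrices} $G^i$ are those of \cite{DS}, up to the normalization of the modes. They are characterized by
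\begin{equation}\label{eq:G}
\tilde\sj^i_b:=\sj^i_b-\E\sj^i_b-\frac{v_i}2(w^i_x+w^i_{x+1}),\qquad \E_\psi\tilde\sj^i_b=\sum_{j,k}G^i_{jk}\psi^j\psi^k+O(|\psi|^3).
\end{equation}
Throughout the paper we assume that $G^1_{11}=0$, and we write
\[
\fb=G^2_{22},\qquad \fc=G^1_{22}.
\]

\subsection{The memory function of the Burgers equation}
Let $Z$ be the stationary solution of
\[
\partial_tZ=D\Delta Z-\fg\nabla Z^2+\sqrt{2D}\,\nabla\dot W .
\]
It is the unique energy solution, and the gradient of the Cole--Hopf solution \cite{GP18}. Its two-point function $\E[Z_t(x)Z_0(0)]\,dx$ is a symmetric probability measure \cite{BQS}, whose variance we call $\Sigma_\fg(t)$. For $\Re z>0$, set
\begin{equation}\label{eq:m}
\fm_\fg(z)=\frac1{\fg^2}\Big(\frac{z^2}2\int_0^\infty e^{-zt}\Sigma_\fg(t)\,dt-D\Big)\quad(\fg\neq0),\qquad \fm_0(z)=(2Dz)^{-1/2}.
\end{equation}
Proposition \ref{prop:m} shows that $\fm_\fg$ is analytic with non-negative real part. It therefore has boundary values $\fm_\fg(i\omega)$ for almost every $\omega$. Lemma \ref{lem:KPZ} shows that there is a universal constant $\mathfrak a\in(0,\infty)$ such that $\Sigma_\fg(t)\sim\mathfrak a|2\fg t|^{4/3}$ as $t\to\infty$, for $\fg\neq0$.

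\subsection{Main result}
Given a timescale $\tau_N$, the fluctuation field of the first mode is
\[
\mathcal Z^N_t(\varphi)=\frac1{\sqrt N}\sum_{x\in\Z}\varphi\Big(\frac{x-\eps v_1\tau_Nt}N\Big)u_x(\tau_Nt),\qquad\varphi\in\mathscr S(\R).
\]
Let $\Psi$ satisfy $\Re\Psi\ge0$ and $\Psi(-k)=\overline{\Psi(k)}$. We denote by $\mathrm{OU}(\Psi)$ the stationary centered Gaussian process with covariance
\[
\E[\mathcal Z_t(\varphi_1)\mathcal Z_0(\varphi_2)]=\frac1{2\pi}\int e^{-t\Psi(k)}\hat\varphi_1(k)\overline{\hat\varphi_2(k)}\,dk,\qquad t\ge0 .
\]

\begin{theorem}[Fluctuations of a mode without self-coupling]\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. If $G^1_{11}=0$, then the finite-dimensional distributions of $\mathcal Z^N$ converge to those of $\mathrm{OU}(\Psi)$ in each of the following cases.
\begin{enumerate}
\item[(i)] If $\gamma>\frac13$ and $\tau_N=N^2$, then $\Psi(k)=Dk^2$. When $\fc=0$, this holds for all $\gamma>\frac14$.
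\item[(ii)] If $\gamma=\frac13$ and $\tau_N=N^2$, then $\Psi(k)=Dk^2+\fc^2k^2\,\fm_\fb(-ivk)$.
\item[(iii)] If $\frac13-\delta<\gamma<\frac13$, $\fb\fc\ne0$ and $\tau_N=N^{5/3+\gamma}$, then
\[
\Psi(k)=\frac{2^{1/3}\Gamma(\frac73)\,\mathfrak a\,\fc^2}{|\fb|^{2/3}|v|^{1/3}}\;|k|^{5/3}\,e^{\frac{i\pi}6\sgn(vk)} .
\]
\item[(iv)] If $\frac13-\delta<\gamma<\frac13$, $\fb=0\neq\fc$ and $\tau_N=N^{3(1+\gamma)/2}$, then
\[
\Psi(k)=\frac{\fc^2}{\sqrt{2D|v|}}\;|k|^{3/2}\,e^{\frac{i\pi}4\sgn(vk)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The four cases cover every mode without self-coupling and every $\gamma>\frac13-\delta$. Since $\fm_\fb\not\equiv0$, the threshold $\frac13$ is sharp when $\fc\ne0$. Cases (iii) and (iv) both occur for every $\kappa\ge3$, by Proposition \ref{prop:app}. Their symbols are the exponents of totally skewed stable laws, with the heavy tail pointing towards the second mode.
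\end{remark}

\begin{remark}
In terms of the stationary KPZ scaling function of \cite{PS}, one has $\mathfrak a=2^{2/3}\int x^2f_{\rm KPZ}$, an identity we do not use. The amplitude in (iii) thus involves the second moment of $f_{\rm KPZ}$, in line with \cite{vB}. The mode-coupling approximation of \cite{Sp,SS} gives $\int f_{\rm KPZ}^2$ in its place. See \cite{MS} for a discussion of the two approaches.
\end{remark}

\subsection{Scales}
Until the end of Section \ref{sec:gauss} we assume $\frac13-\delta<\gamma\le\frac12$. The remaining parts of (i) are simpler and are treated in Remark \ref{rem:easy}. Put
\[
K=N^\delta,\qquad \ell=(N/\eps)^{1/2},\qquad\sigma=\frac\ell N=\frac1{\eps\ell},\qquad\lambda=\eps\ell^{1/2}=N^{(1-3\gamma)/4}.
\]
On the length scale $\ell$, the second mode will be described by the SBE with $\fg=\lambda\fb$.

We write $X\lesssim Y$ if $X\le K^CY$ for large $N$, with an exponent $C$ that does not depend on $\delta$. The constant $\delta$ is chosen last, so that all the quantities $\lesssim N^{-1/12}$ met below are at most $K^{-1}$. We shall use
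\begin{equation}\label{eq:scales}
\begin{gathered}
\lambda\le K^{3/4},\qquad\sigma\le N^{-1/4},\qquad\eps N^{1/4}\lesssim N^{-1/12},\\
\ell^{-1/2}=\lambda\sigma,\qquad\eps N^2\ell^{-1}=\sigma^{-3},\qquad\eps N^2\ell^{-3/2}=\lambda\sigma^{-2}.
\end{gathered}
\end{equation}

\section{Static estimates}\label{sec:static}

Let $\LL=N^2L$, and define
\[
\|g\|_+^2=\|g\|^2+N^2\fD(g),\qquad\|r\|_-=\sup\{|\la g,r\ra|:\|g\|_+\le1\}.
\]
For a local function $g$, the function $g_s=e^{s\LL^*}g$ satisfies $\int_0^t\|g_s\|_+^2ds\le(t+1)\|g\|^2$. Differentiating $\la g_s,U_s\ra$, we obtain for any $C^1$ family $U_s$ in the domain of $\LL$
\begin{equation}\label{eq:energy}
\|e^{t\LL}U_t-U_0\|\le(t+1)\sup_{s\le t}\|(\partial_s+\LL)U_s\|_- .
\end{equation}
The observables to which we apply this are infinite sums. Cutting off their coefficients smoothly, far from the origin, gives local functions that converge in the graph norm. We shall compute with them as with local functions.

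Complete $e_0=1$, $e_1=u$, $e_2=w$ to an orthonormal basis $e_0,\dots,e_\kappa$ of the functions of one site. A \emph{word} is a finitely supported map $\ba:\Z\to\{0,\dots,\kappa\}$. Its non-zero values are its \emph{letters}, and their number is its \emph{degree}. The products $\prod_xe_{\ba(x)}(\eta_x)$ form an orthonormal basis of $L^2(\mu)$, in which $g$ has coefficients $\hat g(\ba)$. A function is \emph{short} if it is carried by words of diameter $\lesssim\ell$.

Let $\E_b$ integrate out the two sites of $b$. Let $\Pi_b$ be the conditional expectation given the configuration outside $b$ and the mass and energy in $b$. The moves across $b$ connect any two states of the bond with the same mass and energy. Hence $\fD(g)$ is comparable to $\sum_b\|(1-\Pi_b)g\|^2$, and
\[
\fD^{\rm ex}(g):=\sum_b\sum_\ba|\hat g(\ba^b)-\hat g(\ba)|^2\le C\fD(g),
\]
where $\ba^b$ is $\ba$ with its two values on $b$ exchanged. Projections on a range of degrees decrease $\fD^{\rm ex}$. So does the projection $\sP$ on the span of $1$ and the $w^i_x$. On that span $\fD$ is a multiple of $\fD^{\rm ex}$, so $\sP$ and $\sQ=1-\sP$ are bounded for $\|\cdot\|_+$ and for $\|\cdot\|_-$.

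Let $\sA_2(g)$ and $\sA_3(g)$ be the sums of $|\hat g(\ba)|^2$ over the words having two, respectively three, letters on consecutive sites. Let $\mathsf B_z(g)$ be the sum over the words whose first two letters are at distance $z$.

\begin{lemma}\label{lem:trace}
If $g$ has degree at most $n$, then for all $M,z\ge1$,
\[
\sA_2(g)+\mathsf B_z(g)\le Cn^2\big(M\fD^{\rm ex}(g)+M^{-1}\|g\|^2\big),\qquad\sA_3(g)\le Cn^2\big(M\fD^{\rm ex}(g)+M^{-1}\sA_2(g)\big).
\]
\end{lemma}

\begin{proof}
Let $z_i$ be the distance between the $i$-th letter and the next one. We increase $z_i$ by one by moving the first $i$ letters one step to the left, one after the other. This takes at most $n$ exchanges, and for fixed $i$ each exchange belongs to at most one such path. So the squared increments of $\hat g$ in $z_i$ have sum at most $n\fD^{\rm ex}(g)$. Now apply the inequality
\[
\sup_z|f(z)|^2\le CM\sum_z|f(z+1)-f(z)|^2+CM^{-1}\sum_z|f(z)|^2
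\]
in the variable $z_i$, and sum over $i$. For $\sA_3$, apply it in $z_{i+1}$ on the set $\{z_i=1\}$.
\end{proof}

Among the functions of one bond, let $\cV_*$ be the range of $1-\Pi_b$. It contains the antisymmetric functions. For $k=2,3$, let $\cV_k$ consist of the functions $V$ with $\E_\psi V=O(|\psi|^k)$. By \eqref{eq:G}, we have $\tilde\sj^i\in\cV_2$ and
\begin{equation}\label{eq:H}
\tilde\sj^i_b-H^i_b\in\cV_3,\qquad H^i_b:=G^i_{11}u_xu_{x+1}+2G^i_{12}u_xw_{x+1}+G^i_{22}w_xw_{x+1}.
\end{equation}

\begin{lemma}[Boltzmann--Gibbs estimates]\label{lem:BG}
Assume that the functions $R_b,G_b,F,r$ below have degree at most $n\lesssim1$.
\begin{enumerate}
\item[(a)] If $\E_bR_b=0$ for all $b$, then $\|\sum_bR_b\|^2\le2n\sum_b\|R_b\|^2$. Also, $\sum_b\|(1-\E_b)F\|^2\le2n\|F\|^2$.
\item[(b)] Suppose that $G_b$ does not depend on the sites of $b$, and that $\sum_b\|G_b\|^2\le1$. Then $\|\sum_bV_bG_b\|_-$ is $\lesssim N^{-1}$ if $V\in\cV_*$, $\lesssim N^{-1/2}$ if $V\in\cV_2$, and $\lesssim N^{-3/4}$ if $V\in\cV_3$.
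\item[(c)] If $r$ is carried by words with two adjacent letters, then $\|r\|_-\lesssim N^{-1/2}\|r\|$. If $r$ is short, then $\|\sQ r\|_-\lesssim\sigma^{1/2}\|r\|$.
\item[(d)] If $V\in\cV_2$, then $\sum_b\|\E_b[V_bF]\|^2\lesssim\fD(F)+\sA_2(F)$.
\end{enumerate}
When $n$ is bounded, the constants in (b) and (d) are bounded.
\end{lemma}

\begin{proof}
Part (a) holds because a word meets at most $2n$ bonds. The case $V\in\cV_*$ of (b) follows from $\la g,V_bG_b\ra=\la(1-\Pi_b)g,V_bG_b\ra$.

Call \emph{pair functions} the linear combinations of the $e_i\otimes e_j$ with $i,j\ge1$. We claim that $\cV_2$ is the sum of $\cV_*$ and the pair functions. A function orthogonal to both is symmetric, of the form $f(\eta_x)+f(\eta_{x+1})$, and invariant under energy transfers. This forces $f$ to be affine on $\{1,\dots,\kappa\}$, so $f$ lies in the span of $1,u,w$. Such functions form exactly the orthogonal complement of $\cV_2$. This proves the claim, and (d) follows.

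Apply Lemma \ref{lem:trace} to the projection of $g$ on degrees at most $n+3$. With $M=N$ and $M=N^{1/2}$, it gives
\[
\sA_2+\mathsf B_z\lesssim N^{-1}\|g\|_+^2,\qquad\sA_3\lesssim N^{-3/2}\|g\|_+^2 .
\]
This proves the first half of (c). Together with (a) and the claim, it proves (b) for $\cV_2$. For the second half of (c), sum $\mathsf B_z$ over $z\lesssim\ell$. The only remaining words consist of one letter $e_i$ with $i\ge3$, and they are covered by (b) because $e_i(\eta_x)\in\cV_2$.

Finally let $V\in\cV_3$. Modulo $\cV_*$, it is a pair function with no symmetric part in $w^j\otimes w^k$. So we may assume that $V=e_i\otimes e_j$ with $i\ge3$. Split $G_b$ into its average over $\eta_{x-1}$ and a remainder. The remainder produces words with three consecutive letters. In the averaged term, decompose $e_i(\eta_x)\in\cV_2$ on the bond $\{x-1,x\}$. This produces a term of type $\cV_*$ and, again, words with three consecutive letters. We conclude by (a) and the bound on $\sA_3$.
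\end{proof}

\section{The resolvent of the Burgers generator}\label{sec:fock}

\subsection{Fock space}
A Fock vector is a sequence $F=(F_m)$ of symmetric kernels on $(\R\times\{1,2\})^m$, with $\|F\|^2=\sum_m\|F_m\|^2/m!$. We call $m$ the degree, and $\diam$ the diameter of the set of variables. The operator $a_i(y)$ freezes one variable at $(y,i)$, and $a_i^*(y)$ is its adjoint. Let $\cS$ be minus the Laplacian acting on kernels, and set
\[
\|\nabla F\|=\|\cS^{1/2}F\|,\qquad\|F\|_s=\|(1+\cS)^{s/2}F\| .
\]
Let $T_u$ and $T_w$ be the sums of the derivatives in the variables of type $1$ and of type $2$, and let $T=T_u+T_w$.

A vector is \emph{pure} if only type $2$ occurs. In this section all vectors are pure and $a=a_2$. The Wiener chaos expansion identifies them with functionals of white noise, and the generator of the SBE reads \cite{GP20}
\[
\cL=-D\cS+\fg(\cB-\cB^*),\qquad\cB=\int a^*(y)^2\,\partial a(y)\,dy,\qquad-\cB^*=2\int a^*(y)a(y)\,\partial a(y)\,dy .
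\]
The kernel of $\cB f$ is $\sum_{i\ne j}\delta(y_i-y_j)\,\partial_if$, where $y_j$ is omitted from the arguments of $f$. Define $\mathcal C_+$ in the same way, with $\partial_if$ replaced by $f$ times the indicator that $y_i$ is its largest argument. Define $\mathcal C_-$ using the smallest argument.

These operators commute with translations, so they decompose along the total momentum $p$. The fibre $p$ consists of the kernels such that $f(y_1+s,\dots,y_m+s)=e^{ips}f(y)$, with norms computed by fixing one variable at $0$. We take $|p|\le1$. Let $h_p$ be the kernel $2e^{ipy_1}\delta(y_1-y_2)$. Then $\la h_p,f\ra=f_2(0,0)$ and $\|h_p\|_{-3/4}\le C$.

\begin{lemma}\label{lem:B}
In each fibre, for $g$ of degree $m\ge3$,
\begin{equation}\label{eq:B1}
|\la g,\cB f\ra|\le m^{3/4}\|g\|^{1/2}\|\nabla g\|^{1/2}\|\nabla f\|,\qquad|\la g,\mathcal C_\pm f\ra|\le\sqrt2\,\|g\|^{1/2}\|\nabla g\|^{1/2}\|f\| .
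\end{equation}
For $f$ of degree at most $n$, and $\cB'$ equal to $\cB$ or $\cB^*$,
\begin{equation}\label{eq:B2}
\|\cS^{-1/2}\cB'f\|+\|\cB'f\|_{-3/4}\le Cn^C\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\la g,\cB f\ra=\int\la a(y)^2g,\partial a(y)f\ra\,dy$. The one-dimensional bound $\sup|g|^2\le\|g\|\|g'\|$ gives
\[
\int\|a(y)^2g\|^2dy\le m(m-1)\|g\|\|\partial_1g\|\le m^{3/2}\|g\|\|\nabla g\| .
\]
For $\mathcal C_+$, the doubled variable $y$ is the largest one, and we use
\[
|g(y,y,\cdot)|^2\le2\int_y^\infty|g\,\partial_1g|(y',y,\cdot)\,dy' .
\]
Integrating over the remaining variables gives an integral over the ordered chamber, which is at most $2\|g\|\|\nabla g\|$. The case of $\mathcal C_-$ is symmetric.

In Fourier variables, $\cB f$ is a sum of at most $n(n+1)$ terms of the form $q\hat f(q,\dots)$ with $q=p_i+p_j$. We have
\[
\int\frac{dp_i}{p_i^2+(q-p_i)^2}\le\frac C{|q|},\qquad\int\frac{dp_i}{(1+p_i^2)^{3/4}}<\infty .
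\]
Hence $\|\cS^{-1/2}\cB f\|\le Cn^C\|f\|_{1/2}$ and $\|\cB f\|_{-3/4}\le Cn^C\|f\|_1$. The bounds for $\cB^*$ follow by duality, from the first of these and from the trace bound above.
\end{proof}

Let $\cL_n$ be the compression of $\cL$ to the degrees $2,\dots,n$. We have
\begin{equation}\label{eq:coercive}
\Re\la f,(z-\cL_n)f\ra=\Re z\,\|f\|^2+D\|\nabla f\|^2 .
\end{equation}
By the Lax--Milgram theorem, $\cR_z=(z-\cL_n)^{-1}$ exists for $\Re z>0$. The function
\[
\fm^n(z,p)=\la h_p,\cR_zh_p\ra
\]
is analytic in $z$ and has non-negative real part. For fixed $z$ it is bounded uniformly in $n$, $p$ and $\fg$.

\subsection{Approaching the imaginary axis}
Assume $|\fg|\le K$, with $K$ large. Let $\nu=K^{-32}$, and let $W$ be the multiplication, in degree $m$, by
\[
W=\exp\big(K^{-26}\diam+K^{-10}m^{1/4}\big).
\]

\begin{lemma}\label{lem:W}
For all $n$ and all $\Re z\ge\nu$, we have $\|W\cR_zr\|\le2\nu^{-1}\|Wr\|$ and $\|W\cR_zh_p\|_1\lesssim1$.
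\end{lemma}

\begin{proof}
By truncating $\diam$, we may assume that $W$ is bounded. Doubling a variable does not change the diameter. Hence, between the degrees $m$ and $m+1$,
\[
W\cB W^{-1}=t_m(\cB-\mathcal C),\qquad W\cB^*W^{-1}=t_m^{-1}(\cB+\mathcal C)^*,
\]
where $\mathcal C=K^{-26}(\mathcal C_+-\mathcal C_-)$ and $0\le\log t_m\le K^{-10}m^{-3/4}$. By \eqref{eq:B1}, the quantity $\Re\la g,W(z-\cL_n)W^{-1}g\ra$ is at least
\[
\nu\|g\|^2+D\|\nabla g\|^2-CK^{-52}\|g\|^2-CK^{-9}\|g\|^{1/2}\|\nabla g\|^{3/2}-CK^{-25}\|g\|^{3/2}\|\nabla g\|^{1/2}.
\]
By Young's inequality, the negative terms total at most $\frac D2\|\nabla g\|^2+CK^{-33}\|g\|^2$. The form is thus at least $\frac\nu2\|g\|^2+\frac D2\|\nabla g\|^2$. Both claims follow, since $W\le2$ on the support of $h_p$.
\end{proof}

From now on $n=\lceil K^{48}\rceil$ unless stated otherwise. Let $\chi$ be the indicator that the degree is less than $n$ and $\diam\le K^{28}$. Note that $1-\chi\le e^{-K^2}W$.

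\begin{proposition}[Localization near the imaginary axis]\label{prop:LAP}
Uniformly for $\omega$ in a compact subset of $\R\setminus\{0\}$, the vector $f=\cR_{\sigma^2+i\omega}h_p$ satisfies
\[
\|f\|_{5/4}\lesssim1,\qquad\|(1-\chi)f\|\le e^{-K}.
\]
\end{proposition}

\begin{proof}
Let $z=\nu+i\omega$. We first improve the trivial bound $\|\nu\cR_z\|\le1$ to
\begin{equation}\label{eq:gain}
\|\nu\cR_zr\|\le CK^{-1}\|r\|+2e^{-K^2}\|Wr\| .
\end{equation}
Let $g=\cR_zr$. Pair the equation with $g_m$, take imaginary parts, and sum over $m\le K^{28}$. By \eqref{eq:B1},
\[
|\omega|\sum_{m\le K^{28}}\|g_m\|^2\le\|g\|\|r\|+CK^{22}\|g\|^{1/2}\|\nabla g\|^{3/2}.
\]
Now let $m>K^{28}$. On the support of $\chi$, once the other variables are fixed, $y_1$ ranges over an interval of length at most $2K^{28}$. Therefore
\[
\|\chi g_m\|^2\le2K^{28}\|g_m\|\|\partial_1g_m\|\le2K^{14}\|g_m\|\|\nabla g_m\| .
\]
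By \eqref{eq:coercive}, $\|g\|\le K^{32}\|r\|$ and $\|\nabla g\|\le CK^{16}\|r\|$. Altogether, $\|g\|^2\le CK^{62}\|r\|^2+e^{-2K^2}\|Wg\|^2$. With Lemma \ref{lem:W}, this gives \eqref{eq:gain}.

Next define $r_0=\cR_zh_p$ and $r_{j+1}=(\nu-\sigma^2)\cR_zr_j$. Then $\|Wr_j\|\le2^j\|Wr_0\|$, and \eqref{eq:gain} yields
\[
\|r_j\|\le\big((C/K)^j+2^{j+1}e^{-K^2}\big)\|Wr_0\| .
\]
By the resolvent identity, with $j_0=\lceil K\rceil$,
\[
f=\sum_{j\le j_0}r_j+(\nu-\sigma^2)\cR_{\sigma^2+i\omega}\,r_{j_0}.
\]
The last term has norm at most $\sigma^{-2}\|r_{j_0}\|\le e^{-2K}$. This proves $\|f\|\lesssim1$ and the bound on $(1-\chi)f$. Then \eqref{eq:coercive} gives $\|f\|_1\lesssim1$. Finally, the equation and \eqref{eq:B2} give $\|(1+D\cS)f\|_{-3/4}\lesssim1$.
\end{proof}

\begin{proposition}\label{prop:m}
For $\omega$ as above, $|\fm^n(\sigma^2+i\omega,p)-\fm^n(\sigma^2+i\omega,0)|\lesssim|p|$. For $\Re z\ge\nu$, we have $|\fm^n(z,0)-\fm_\fg(z)|\le e^{-K}$.
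\end{proposition}

\begin{proof}
Multiplication by $e^{ip\max_jy_j}$ maps the fibre $0$ onto the fibre $p$, and $h_0$ to $h_p$. Conjugation by it changes $\cB$ by $ip\,\mathcal C_+$. By \eqref{eq:B1}, it changes the form of $\cL_n$ by at most $C(1+|\fg|)|p|\,\|g\|_1\|f\|_1$, for any $n$. The first claim follows from the resolvent identity and Proposition \ref{prop:LAP}. That proposition also applies to the adjoint, which is obtained by changing the signs of $\omega$ and $\fg$. For fixed $z$ and $\fg$, the same argument shows that $\fm^n(z,\cdot)$ is Lipschitz at $0$, uniformly in $n$.

Let $n'>n$, and let $f$ solve the equation at level $n'$. Its projection on degrees at most $n$ solves the equation at level $n$, up to the term $\fg\cB^*f_{n+1}$. By Lemma \ref{lem:W} and \eqref{eq:B2}, this term has $\|\cdot\|_{-1}$-norm $\lesssim n^C\exp(-K^{-10}n^{1/4})$. Hence $\fm^n(z,p)$ has a limit $\fm(z,p)$ as $n\to\infty$, and it is within $e^{-K}$ of this limit for $n\ge K^{48}$.

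It remains to identify $\fm(z,0)$. For $\fg=0$ it equals $\frac1\pi\int(z+2Dq^2)^{-1}dq=\fm_0(z)$. In general, let $e_p$ be the kernel $e^{ipy}$ of degree one, and let $f=\cR_zh_p$. Since $\cB e_p=iph_p$,
\[
(z-\cL)(e_p+ip\fg f)=\big(z+p^2(D+\fg^2\fm^n(z,p))\big)e_p-ip\fg^2\cB f_n .
\]
The last term tends to $0$ in $\|\cdot\|_{-1}$ as $n\to\infty$, as above.

We use two facts about energy solutions \cite[Section 3]{GP18}: It\^o's formula holds for polynomial cylinder functions, and $\E|\int_0^tF(Z_s)ds|^2\le Ct(1+t)\|F\|_{-1}^2$. They imply that the resolvent of $Z$ is bounded from $\|\cdot\|_{-1}$ to $L^2$, and that it maps $(z-\cL)F$ to $F$ whenever $F$ has finite degree and $\|F\|_1<\infty$. Superpose the last display over $p$, apply this resolvent, and project on degree one. The Fourier transform $\hat S(t,p)$ of the two-point function then satisfies
\[
\int_0^\infty e^{-zt}\hat S(t,p)\,dt=\frac1{z+p^2(D+\fg^2\fm(z,p))} .
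\]
Subtract both sides from $1/z$, divide by $p^2$, and let $p\to0$. Fatou's lemma for real $z$ shows that $\Sigma_\fg$ has a finite Laplace transform. Dominated convergence then gives $\fm(z,0)=\fm_\fg(z)$.
\end{proof}

\section{From Fock space to the particle system}\label{sec:lift}

We return to two types, and we take $\fg=\lambda\fb$. For $j\le3$, let $|F|_j$ be the Fock norm of the kernels
\[
y\mapsto\sup_{|y'-y|_\infty\le K^{-C}}|\nabla^jF_m(y')| ,
\]
and let $|F|=\sum_j|F|_j$. We call $F$ \emph{tame} if $|F|<\infty$ and both its degree and the diameters in its support are $\lesssim1$.

Let $\varrho$ be a smooth, even probability density supported in $[-1,1]$. For $\Lambda$ a power of $K$, let $\Gamma_\Lambda$ convolve each variable twice with $\Lambda\varrho(\Lambda\,\cdot)$. Its symbol lies in $[0,1]$ and is at least $1-C\sum_jp_j^2/\Lambda^2$. For $F$ of degree $\lesssim1$, we have
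\begin{equation}\label{eq:moll}
\begin{gathered}
|\Gamma_\Lambda F|\lesssim\|F\|_{-1},\qquad\|(1-\Gamma_\Lambda)F\|_1\le C\Lambda^{-1/4}\|F\|_{5/4},\\
\|\cS^{-1/2}(1-\Gamma_\Lambda)F\|\le C\Lambda^{-1/4}\|F\|_{-3/4}.
\end{gathered}
\end{equation}
The last two bounds are read off the symbol. For the first, one convolution maps $\|\cdot\|_{-1}$ to $L^2$. The other controls the local suprema, because the supremum of $\Lambda\varrho(\Lambda\,\cdot)$ over shifts of size $K^{-C}$ has integral $1+O(\Lambda K^{-C})$.

\subsection{The lifting}
At time $s$, place the site $x$ at $y_x=(x-\eps v_1N^2s)/\ell$. All the estimates below are uniform in this shift. Introduce the commuting operators
\[
\psi^i_x=\ell^{-1/2}a_i(y_x),\qquad\theta_b=\psi_{x+1}-\psi_x .
\]
For tame $F$, the definition of $|F|$ gives
\begin{equation}\label{eq:count}
\sum_x|\psi_xF|_0^2\lesssim|F|_0^2,\qquad\sum_b|\theta_bF|_0^2\lesssim\ell^{-2}|F|^2 .
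\end{equation}
Each additional factor $\psi$ multiplies the right-hand sides by at most $K^C\ell^{-1}$, and a second factor $\theta$ by at most $K^C\ell^{-3}$.

Consider the power series
\[
\pi(\eta_x,\psi)=\frac{e^{\psi\cdot\bw_x}}{\E e^{\psi\cdot\bw_x}}=\sum_\alpha\pi_\alpha(\eta_x)\psi^\alpha .
\]
Its coefficients satisfy $|\pi_\alpha|\le C^{|\alpha|}$, and they are centered for $\alpha\ne0$. Define $JF$ and $IF$ to be the components of degree zero of
\[
\prod_x\pi(\eta_x,\psi_x)\,F\qquad\text{and}\qquad\prod_x(1+\psi_x\cdot\bw_x)\,F .
\]
Both are short functions of $\eta$. The coefficient of $IF$ on a word of degree $m$ with letters in $\{1,2\}$ is $\ell^{-m/2}F_m$, evaluated at the positions $y_x$ and types of the letters. In particular $\|IF\|\le|F|_0$. For a function $f$ on $\R$, we write $u(f)=w^1(f)$ and $w(f)=w^2(f)$ for the vectors of degree one with kernel $f$ and type $1$ or $2$.

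\begin{lemma}\label{lem:J}
For tame $F$, we have $\|JF-IF\|\lesssim\ell^{-1/2}|F|_0$ and $\fD(JF)\lesssim\ell^{-2}|F|^2$.
\end{lemma}

\begin{proof}
Consider all the liftings $J'$ that use $\pi$ on some sites and $1+\psi\cdot\bw$ on the others. We show by induction on the degree that $\|J'F\|\le2|F|_0$. Changing one site at a time gives
\[
J'F-IF=\sum_x\sum_{|\alpha|\ge2}\pi_\alpha(\eta_x)\,J'_x(\psi_x^\alpha F),
\]
where $x$ runs over the sites at which $J'$ uses $\pi$, and $J'_x$ is another such lifting, averaged over $\eta_x$. By Lemma \ref{lem:BG}(a), the induction hypothesis and \eqref{eq:count}, the right-hand side has norm $\lesssim\ell^{-1/2}|F|_0$. This closes the induction and proves the first bound.

The product $\pi(\eta_x,\psi_x)\pi(\eta_{x+1},\psi_{x+1})$ is invariant under the moves across $b$ when $\theta_b=0$. So every term of $(1-\Pi_b)JF$ contains a factor $\theta_b$, and \eqref{eq:count} gives the second bound.
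\end{proof}

In the other direction, we associate a Fock vector $\tilde g$ to a function $g=\sQ g$. Given $m\le n+1$ points of $\Z\times\{1,2\}$, possibly repeated, order them lexicographically and move the $r$-th point $r$ sites to the right. This maps multisets injectively to words. Let $\check g_m$ be the value of $\hat g$ on the resulting word. Let $\tilde g_m$ be the multilinear interpolation of $\ell^{m/2}\check g_m$ on the grid $(y_x)$. Note that $\tilde g$ has no component of degree $0$ or $1$.

\begin{lemma}\label{lem:dual}
Let $g=\sQ g$ with $\|g\|_+\le1$. Then $\|\tilde g\|\le1$ and $\|\nabla\tilde g\|\lesssim\sigma$. If $F$ is tame of degree at most $n+1$, then
\begin{equation}\label{eq:d1}
|\la g,JF\ra-\la\tilde g,F\ra|\lesssim N^{-1/2}(|F|_0+|F|_1).
\end{equation}
Let $G(y)$ be a family of vectors of degree less than $n$, which is tame when $y$ is counted as one more variable. Then, for $j\le k$,
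\begin{equation}\label{eq:d2}
\Big|\Big\la g,\sum_bw^j_xw^k_{x+1}\E_bIG(y_x)\Big\ra-\Big\la\tilde g,\int a_j^*a_k^*G(y)\,dy\Big\ra\Big|\lesssim N^{-1/2}(|G|_0+|G|_1).
\end{equation}
\end{lemma}

\begin{proof}
Moving one point by one step moves one letter of the word through at most $m$ exchanges. Each exchange arises from at most $Cm$ such steps. So the squared increments of $\check g$ have sum $\lesssim\fD^{\rm ex}(g)\le CN^{-2}$. Interpolation is an average, and the bounds on $\tilde g$ follow.

We can write $\la\tilde g,F\ra=\la g,I'F\ra$, where $I'F$ is short. A word with no adjacent letters comes from $m$ distinct points. On such a word, the coefficients of $I'F$ and $IF$ differ only through displacements of size $O(m/\ell)$ in the arguments of $F$. By \eqref{eq:count}, the words with adjacent letters carry a norm $\lesssim\ell^{-1/2}|F|_0$ in both functions. Hence $\|I'F-JF\|\lesssim\ell^{-1/2}(|F|_0+|F|_1)$, and Lemma \ref{lem:BG}(c) gives \eqref{eq:d1}.

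For \eqref{eq:d2}, normalize $|G|_0+|G|_1=1$. The value $\tilde g(y,y,\cdot)$ is an average of values $\check g(x,x',\cdot)$ with $|x-x'|\le1$, suitably rescaled. Replacing $x'$ by $x$ costs $\lesssim\ell^{1/2}N^{-1}$. After this replacement, both pairings are pairings of $g$ with functions of norm $\lesssim\ell^{1/2}$ carried by words with adjacent letters. On the words with exactly one adjacent pair, the coefficients agree up to displacements $O(m/\ell)$. The other words carry a norm $\lesssim1$. So the two functions differ by $\lesssim1$ in $L^2$, and Lemma \ref{lem:BG}(c) concludes.
\end{proof}

\subsection{Action of the generator}
In the next statement, $\partial_s$ acts only on the positions $y_x$. Define
\[
\cM=\lambda\int\big(G^2_{11}a_1^*a_1^*+2G^2_{12}a_1^*a_2^*+2G^2_{12}a_1^*a_2\big)\,\partial a_2\,dy .
\]

\begin{proposition}\label{prop:transfer}
Let $F$ be tame, and set $\mathcal XF=(\partial_s+\LL)JF-\sigma^{-3}v\,JT_wF$.
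\begin{enumerate}
\item[(a)] We have $\|\sQ\mathcal XF\|_-\lesssim\sigma^{-3/2}|F|$.
\item[(b)] If $F$ is pure of degree less than $n$, and $g=\sQ g$ with $\|g\|_+\le1$, then
\[
|\la g,\mathcal XF\ra-\sigma^{-2}\la\tilde g,(\cL+\cM)F\ra|\lesssim N^{-1/12}\sigma^{-1}|F| .
\]
\item[(c)] If $F_0=F_1=0$, then $\sP JF=JF'$ for a vector $F'$ of degree one with $|F'|\lesssim\ell^{-1/2}|F|$. Moreover,
\[
\Big\|\sP\LL\sQ JF-\lambda\sigma^{-2}\sum_{i,j,k}G^i_{jk}\,Jw^i\big(\partial_y[F_2^{jk}(y,y)]\big)\Big\|\lesssim\sigma^{-2}\ell^{-1/2}|TF| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Expand $\pi_b=\pi(\eta_x,\psi_x)\pi(\eta_{x+1},\psi_{x+1})$ in powers of $\psi=\psi_x$ and $\theta=\theta_b$. A term $V\psi^\alpha\theta^{\alpha'}$ in the expansion of $(S_b+\eps A_b)\pi_b$ contributes
\[
N^2\sum_bV_b\,\E_bJ(\psi_x^\alpha\theta_b^{\alpha'}F)
\]
to $\LL JF$. The coefficients grow at most exponentially with the order, so the series converge geometrically by \eqref{eq:count}.

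For the symmetric part,
\[
S_b\pi_b=D\,\theta\cdot(\bw_x-\bw_{x+1})+O(\theta\psi,\theta^2),
\]
and all the coefficients lie in $\cV_*$. By Lemma \ref{lem:BG}(b), the remainder contributes $\lesssim\sigma^{-1}\ell^{-1/2}|F|$ in $\|\cdot\|_-$.

For the antisymmetric part, let $\Phi(\psi)=D\,\E_\psi\zeta_0$. By \eqref{eq:Ab}, $\E A_b\pi_b=\Phi(\psi_{x+1})-\Phi(\psi_x)$. Differentiating at $\theta=0$ gives $\partial_i\Phi=\E_\psi\sj^i$. Define $B_b$ by
\[
A_b\pi_b=\pi_b\big[\Phi(\psi_{x+1})-\Phi(\psi_x)\big]+\frac12\sum_iv_i\theta^i\big(\partial_{\psi^i_x}+\partial_{\psi^i_{x+1}}\big)\pi_b+B_b .
\]
The first term telescopes when summed over $b$. The second contributes $\sigma^{-3}J(v_1T_u+v_2T_w)F$, with centered differences in place of derivatives. The discretization error is $\lesssim\sigma^{-3}\ell^{-2}|F|=\eps^2\sigma^{-1}|F|$. Adding $\partial_sJF=-\sigma^{-3}v_1JTF$, we obtain $\sigma^{-3}vJT_wF$.

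All the coefficients of $B_b$ are centered, and
\begin{align*}
B_b&=\pi(\eta_x,\psi)\pi(\eta_{x+1},\psi)\sum_i\theta^i\big(\tilde\sj^i_b-\E_\psi\tilde\sj^i_b\big)+O(\theta^2)\\
&=\sum_i\theta^i\,\tilde\sj^i_b+\sum_{i,j}\theta^i\psi^j\,\tilde\sj^i_b\,(w^j_x+w^j_{x+1})+O(\theta\psi^2,\theta^2).
\end{align*}
By Lemma \ref{lem:BG}(a) and (c), the remainder contributes $\lesssim\eps\sigma^{-3/2}|F|$ after projection by $\sQ$. By \eqref{eq:G},
\[
\tilde\sj^i_b\,(w^j_x+w^j_{x+1})-\sum_kG^i_{jk}(w^k_x+w^k_{x+1})\in\cV_2 ,
\]
and this difference also contributes $\lesssim\eps\sigma^{-3/2}|F|$. By \eqref{eq:H}, replacing $\tilde\sj^i$ by $H^i$ in the first sum costs $\lesssim\eps N^{1/4}\sigma^{-1}|F|$. All these errors are $\lesssim N^{-1/12}\sigma^{-1}|F|$, and three terms remain:
\begin{gather*}
X_1=DN^2\sum_b(\bw_x-\bw_{x+1})\cdot\E_bJ\theta_bF,\qquad X_2=\eps N^2\sum_{b,i}H^i_b\,\E_bJ\theta^i_bF,\\
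X_3=\eps N^2\sum_{b,i,j,k}G^i_{jk}(w^k_x+w^k_{x+1})\,\E_bJ\psi^j_x\theta^i_bF .
\end{gather*}
By Lemma \ref{lem:BG}, each satisfies $\|\sQ X_l\|_-\lesssim\sigma^{-3/2}|F|$. This proves (a).

We turn to (b). By Lemma \ref{lem:J} and the same bounds, replacing $J$ by $I$ in the $X_l$ costs $\lesssim\ell^{-1/2}\sigma^{-3/2}|F|$, which is admissible. We then compare coefficients.

The coefficients of $X_1$ are given by $DN^2$ times the discrete Laplacian of the kernel, with the steps onto occupied sites removed. For each adjacent pair, the removed steps add up to
\[
F(y_x,y_x,\cdot)+F(y_{x+1},y_{x+1},\cdot)-2F(y_x,y_{x+1},\cdot).
\]
Since $F$ is pure, it is symmetric in these two positions, so this is a second difference, of order $\ell^{-2}$. The words with adjacent letters carry a relative norm $\lesssim\ell^{-1/2}$. Hence, up to short functions of norm $\lesssim\sigma^{-2}\ell^{-1/2}|F|$,
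\[
X_1=-D\sigma^{-2}I\cS F,\qquad X_3=2\lambda\sigma^{-2}\sum_kG^2_{2k}\,I\int a_k^*a_2\,\partial a_2F\,dy .
\]
We apply Lemma \ref{lem:BG}(c) and \eqref{eq:d1} to these two terms. To $X_2$ we apply \eqref{eq:d2} with $G(y)=\partial a_2(y)F$, which yields $\lambda\sigma^{-2}\sum_{j,k}G^2_{jk}\int a_j^*a_k^*\,\partial a_2F\,dy$. The three limits add up to $\sigma^{-2}(\cL+\cM)F$. The errors are $\lesssim\sigma^{-2}N^{-1/2}|F|=\eps^{1/2}\sigma^{-1}|F|$. This proves (b).

For (c), the coefficient of $w^i_x$ in $JF$ is the component of degree zero of $\sum_{|\alpha|\ge2}\E[w^i\pi_\alpha]\psi_x^\alpha F$. The claim on $F'$ thus follows from \eqref{eq:count}. Since $L^*=S-\eps A$, the coefficient of $w^i_x$ in $\LL\sQ JF$ is
\[
\eps N^2\big\la\tilde\sj^i_{\{x,x+1\}}-\tilde\sj^i_{\{x-1,x\}},JF\big\ra .
\]
By \eqref{eq:G},
\[
\E[\tilde\sj^i_b\pi_b]=\sum_{j,k}G^i_{jk}\psi^j\psi^k+O(\psi^3,\theta\psi,\theta^2).
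\]
The difference between two consecutive bonds is $\ell^{-1}$ times an average of the same expression evaluated on translates of $TF$. Now \eqref{eq:count} and \eqref{eq:scales} give the claim.
\end{proof}

\section{The corrector}\label{sec:corrector}

Fix $t>0$ and a symmetric compact set $\mathcal K\subset\R\setminus\{0\}$. Let $\varphi$ be real, with $\|\varphi\|\le C$ and $\hat\varphi$ supported in $\mathcal K$. For $0\le s\le t$, define
\begin{gather*}
\Psi_N(k)=k^2\big(D+\lambda^2\fc^2\,\fm^n(\sigma^2-ivk,0)\big),\qquad\hat\varphi_s=e^{-(t-s)\Psi_N}\hat\varphi,\\
Y_s=N^{-1/2}\sum_x\varphi_s(\sigma y_x)\,u_x .
\end{gather*}
The function $\varphi_s$ is real, $\|\varphi_s\|\le\|\varphi\|$, and $\|\partial_s\varphi_s\|\lesssim1$ by Proposition \ref{prop:LAP}. The sequence
\[
q_x=N^{1/2}\big(\varphi_s(\sigma y_{x+1})-\varphi_s(\sigma y_x)\big)
\]
satisfies $\|q\|_\infty\le CN^{-1/2}$. Its $j$-th discrete derivative has $\ell^2$ norm $O(N^{-j})$, for $j\ge0$.

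\begin{proposition}\label{prop:corrector}
There are observables $F_s=F^{\rm loc}_s+F^{\rm far}_s$ such that
\[
\|(\partial_s+\LL)(Y_s+F_s)\|_-\le CK^{-1}.
\]
The function $F^{\rm loc}$ is short, has degree $\lesssim1$, and satisfies $\|F^{\rm loc}\|\lesssim\sigma$ and $\|F^{\rm loc}\|_+\lesssim1$. The function $F^{\rm far}$ is a linear combination of the $u_xw_{x'}$ with $x'\ge x+2$, and $\|F^{\rm far}\|_+\le CN^{-1/4}$.
\end{proposition}

\begin{proof}
A term is called \emph{negligible} if its norm $\|\cdot\|_-$ is $O(K^{-1})$. The correctors will be linear in $\varphi_s$ and of norm $\lesssim N^{-1/4}$. The part of $\partial_s$ that falls on $\varphi_s$ inside them is therefore negligible.

Write $Y(\phi)=N^{-1/2}\sum_x\phi(\sigma y_x)u_x$. A summation by parts gives, in $L^2$,
\begin{equation}\label{eq:LY}
(\partial_s+\LL)Y_s=Y(\partial_s\varphi_s+D\varphi_s'')+\eps N\sum_bq_x\,\tilde\sj^1_b+O(N^{-1}).
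\end{equation}
Recall that $G^1_{11}=0$. By \eqref{eq:H} and Lemma \ref{lem:BG}(b), we may replace $\tilde\sj^1_b$ by $2G^1_{12}u_xw_{x+1}+\fc\,w_xw_{x+1}$, at a cost $C\eps N^{1/4}$.

\medskip\noindent\emph{Step 1: the crossed term.}
For a sequence $\varkappa$, let $Q[\varkappa]=\sum_{x,z}q_x\varkappa(z)u_xw_{x+z}$. Let $\vartheta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
\varkappa(z)=\vartheta(z/N^{1/2})-\vartheta(z/N^{3/2}),\qquad F^{\rm far}=-\frac{2G^1_{12}}{vN}\,Q[\varkappa].
\]
The kernel of $F^{\rm far}$ has $\ell^2$ norm $O(N^{-1/4})$, and its discrete gradient has norm $O(N^{-5/4})$. This gives the bound on $\|F^{\rm far}\|_+$, and also $\|N^2SF^{\rm far}\|_-\le CN^{-1/4}$.

The kernel vanishes near the diagonal, so $A$ acts on each product $u_xw_{x+z}$ by the Leibniz rule. By Lemma \ref{lem:BG}(b), the terms containing $\tilde\sj^i$ contribute at most
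\[
C\eps N^2\cdot N^{-1/2}\cdot N^{-5/4}=C\eps N^{1/4}.
\]
The linear parts of the currents, together with the motion of the frame, give $-2G^1_{12}\eps N\,Q[\varkappa']$ up to $O(\eps)$ in $L^2$. Here $\varkappa'$ is the centered difference of $\varkappa$.

Write $\varkappa'=\varkappa_1-\varkappa_2$, according to the two terms of $\varkappa$. Then $\eps N\|Q[\varkappa_2]\|\le C\eps N^{1/4}$. The sequence $\varkappa_1$ is a probability distribution on $\{1,\dots,3N^{1/2}\}$. Moving the letter $w$ by at most $3N^{1/2}$ exchanges gives
\[
|\la g,Q[\mathbf 1_{z=1}-\varkappa_1]\ra|\le CN^{1/4}\fD^{\rm ex}(g)^{1/2}.
\]
Hence $F^{\rm far}$ cancels the crossed term, up to $C(\eps N^{1/4}+N^{-1/4})$.

\medskip\noindent\emph{Step 2: the square of the second mode.}
Let $f(y)=\sigma^{1/2}\varphi_s(\sigma y)$, so that $Y_s=Ju(f)$. Let $h$ be the pure vector with kernel $2f'(y_1)\delta(y_1-y_2)$. Define
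\[
F^0=\lambda\fc\,(\sigma^2-\sigma^{-1}vT-\cL_n)^{-1}h,\qquad F^1=\Gamma_\Lambda\chi F^0 .
\]
Only the fibres $p=\sigma k$ with $k\in\mathcal K$ occur, and in such a fibre the spectral parameter is $\sigma^2-ivk$. By Proposition \ref{prop:LAP},
\[
\|F^0\|_{5/4}\lesssim\sigma,\qquad\|(1-\chi)F^0\|\lesssim e^{-K}.
\]
By \eqref{eq:moll}, the vector $F^1$ is tame, and $|T^jF^1|\lesssim\sigma^{1+j}$ for each fixed $j$.

Let $g=\sQ g$ with $\|g\|_+\le1$. By Lemma \ref{lem:dual} and Proposition \ref{prop:transfer}(b),
\begin{equation}\label{eq:step2}
\Big\la g,\ \eps N\fc\sum_xq_xw_xw_{x+1}+(\partial_s+\LL)JF^1\Big\ra=\sigma^{-2}\la\tilde g,\,r+\cM F^1\ra+O(K^{-1}),
\end{equation}
where
\[
r=\lambda\fc\,h+(\sigma^{-1}vT+\cL_n)F^1=\sigma^2F^0+(\sigma^{-1}vT+\cL_n)(F^1-F^0).
\]
We have used that $F^1$ has degree less than $n$ and that $\tilde g$ has no component of degree one.

The term $\sigma^2F^0$ contributes $\lesssim\sigma$ to \eqref{eq:step2}. The error caused by $\chi$ is smaller than any power of $N$. By \eqref{eq:B2} and \eqref{eq:moll},
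\[
\|\cS^{-1/2}(\sigma^{-1}vT+\cL_n)(1-\Gamma_\Lambda)F^0\|\lesssim\Lambda^{-1/4}\sigma .
\]
Since $\|\nabla\tilde g\|\lesssim\sigma$, this term contributes $\lesssim\Lambda^{-1/4}$, with an exponent of $K$ that does not depend on $\Lambda$. We fix $\Lambda$ to be a power of $K$ so large that this contribution is at most $K^{-1}$.

\medskip\noindent\emph{Step 3: the term $\cM F^1$.}
We claim that $\cM F^1=T_uG+G'$, where $G$ and $G'$ have degree and diameter $\lesssim1$, and
\begin{equation}\label{eq:GG}
\|G\|_{-3/4}\lesssim\sigma,\qquad\|TG\|_{-3/4}+\|G'\|_{-3/4}\lesssim\sigma^2 .
\end{equation}
For the first and third parts of $\cM$, this follows from the identities
\[
\int a_1^*a_1^*\,\partial a_2F^1=T_u\int a_1^*a_1^*a_2F^1,\qquad 2\int a_1^*a_2\,\partial a_2F^1=T_u\int a_1^*a_2a_2F^1 .
\]
For the second part, let $y_0$ be the variable of type $1$. Its kernel is a multiple of
\[
\sum_i\delta(y_0-y_i)\,\partial_iF^1_m=\partial_0\Big[\frac1m\sum_{i,j}(\mathbf 1_{y_0>y_i}-\mathbf 1_{y_0>y_j})\,\partial_iF^1_m\Big]+\frac1m\sum_j\delta(y_0-y_j)\,TF^1_m .
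\]
The bracket vanishes unless $y_0$ lies between two of the other variables. The last term goes into $G'$. Now \eqref{eq:GG} follows from $|T^jF^1|\lesssim\sigma^{1+j}$. We discard the components of degree one, which $\tilde g$ does not see.

Since $T_u=T-T_w$, for any $\Lambda'$ we have
\[
\cM F^1=(1-\Gamma_{\Lambda'})\cM F^1+\Gamma_{\Lambda'}(TG+G')-T_w\Gamma_{\Lambda'}G .
\]
By \eqref{eq:moll}, the first term contributes $\lesssim(\Lambda')^{-1/4}$ to \eqref{eq:step2}. We fix a power $\Lambda'$ of $K$ that makes this at most $K^{-1}$. By \eqref{eq:d1} and Lemma \ref{lem:BG}(c), the second term contributes $\lesssim\sigma^{1/2}$. To cancel the third, set
\[
F^2=\sigma v^{-1}\Gamma_{\Lambda'}G,\qquad|F^2|\lesssim\sigma^2,\qquad|TF^2|\lesssim\sigma^3 .
\]
By Proposition \ref{prop:transfer}(a) and \eqref{eq:d1},
\[
\la g,(\partial_s+\LL)JF^2\ra=\sigma^{-2}\la\tilde g,T_w\Gamma_{\Lambda'}G\ra+O(K^{-1}).
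\]

\medskip\noindent\emph{Step 4: the linear terms.}
We use $\sQ J(F^1+F^2)$ as a corrector. By Proposition \ref{prop:transfer}(c), it differs from $J(F^1+F^2)$ by $JF'$, where $F'$ has degree one and $|F'|\lesssim\ell^{-1/2}\sigma$. By part (a) of the same proposition, $\sQ(\partial_s+\LL)JF'$ is negligible. Steps 2 and 3 therefore show that the image of this corrector under $\sQ(\partial_s+\LL)$ cancels the term $\eps N\fc\sum_xq_xw_xw_{x+1}$.

Its image under $\sP(\partial_s+\LL)$ is given by Proposition \ref{prop:transfer}(c). The contribution of $F^2$ is $\lesssim\sigma$. With $f_1(y)=F^1_2(y,y)$, what remains is
\begin{equation}\label{eq:lin}
\lambda\sigma^{-2}\big(\fc\,Ju(f_1')+\fb\,Jw(f_1')\big).
\end{equation}
The function $F^0_2(y,y)$ is obtained from $\lambda\fc f'$ by the Fourier multiplier $\fm^n(\sigma^2-ivk,\sigma k)$. By the trace inequality and \eqref{eq:moll}, its derivative differs from $f_1'$ by $\lesssim\Lambda^{-1/4}\sigma^2$ in $L^2$. This error is negligible if $\Lambda$ was chosen large enough. By Proposition \ref{prop:m}, the first term of \eqref{eq:lin} is thus, up to a negligible error, $Y(\phi)$ with
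\[
\hat\phi=-\lambda^2\fc^2k^2\,\fm^n(\sigma^2-ivk,0)\,\hat\varphi_s .
\]
By the definition of $\varphi_s$, it cancels the first term on the right of \eqref{eq:LY}.

Finally, let $F^3=-\sigma\lambda\fb v^{-1}w(f_1)$, so that $|T^jF^3|\lesssim\sigma^{2+j}$. The transport term $\sigma^{-3}vJT_wF^3$ cancels the second term of \eqref{eq:lin}. By Proposition \ref{prop:transfer}(a), $\sQ\mathcal XF^3$ is negligible. The function $\sP\mathcal XF^3$ consists of a discrete Laplacian and a discretization error, and has norm $\lesssim\sigma^2$.

We take $F^{\rm loc}=\sQ J(F^1+F^2)+JF^3$. The stated bounds follow from Lemma \ref{lem:J}.
\end{proof}

\section{Gaussian fluctuations}\label{sec:gauss}

\begin{proposition}\label{prop:gauss}
Uniformly over $\varphi$ as in Section \ref{sec:corrector} and over bounded $t$,
\[
\Big\|e^{t\LL}e^{iY_t}-\exp\big(iY_0-\tfrac12\|\varphi\|^2+\tfrac12\|\varphi_0\|^2\big)\Big\|\longrightarrow0 .
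\]
\end{proposition}

\begin{proof}
Let $U_s=e^{iY_s}(1+iF_s)$. Write $c^\eps_b=c_b(1+\frac\eps2\sd\zeta_{x+1})$ for the rates of $L$. A move across $b$ changes $Y$ by $N^{-1}q_x\,\sd u_{x+1}$. Expanding the exponential to second order, we find
\begin{multline}\label{eq:LU}
e^{-iY}(\partial_s+\LL)U=i(\partial_s+\LL)(Y+F)-F\,(\partial_s+\LL)Y-N\sum_bq_x\Xi_b\\
-\frac12\sum_bq_x^2\sum_{\eta'}c^\eps_b\,(\sd u_{x+1})^2+O(N^{-1/2}+\|F\|)
\end{multline}
in $L^2$, where $\Xi_b=\sum_{\eta'}c^\eps_b\,\sd u_{x+1}\,\sd F$. We show that the right-hand side is a constant $\beta_s$, with $|\beta_s|\lesssim1$, plus a negligible term. The first term is negligible by Proposition \ref{prop:corrector}. The fourth has bounded mean and variance $O(N^{-1})$. Recall that $\|F\|\lesssim N^{-1/4}$.

For a centered bond function $V$, we use the decomposition
\[
V_bF=V_b\,\E_bF+(1-\E_b)\big[V_b(1-\E_b)F\big]+\E_b[V_bF].
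\]
With Lemma \ref{lem:BG}(a) and the Cauchy--Schwarz inequality, it gives $\|F\sum_bp_bV_b\|\lesssim\|p\|_{\ell^2}\|F\|$ for any sequence $p$. Hence the first term and the error term of \eqref{eq:LY} remain negligible after multiplication by $F$.

For the product $\eps NF\sum_bq_x\tilde\sj^1_b$, use the decomposition with $V=\tilde\sj^1$. By Lemma \ref{lem:BG}(b), the first part has norm $\|\cdot\|_-\lesssim\eps N^{1/2}\|F\|$. By Lemma \ref{lem:BG}(a) and the bound on $\|q\|_\infty$, the second part obeys the same estimate. Both are $\lesssim\eps N^{1/4}$.

Next, $\|\Xi_b\|\le C\|(1-\Pi_b)F\|$. So Lemma \ref{lem:BG}(a) gives $\|N\sum_bq_x(1-\E_b)\Xi_b\|\lesssim N^{-1/2}$. Moreover, $\E_b\Xi_b=\E_b[V'_bF]$ for a bounded $V'\in\cV_*$. It remains to consider
\[
\sum_bq_x\,\E_b[\hat V_bF],\qquad\hat V=\eps N\,\tilde\sj^1+NV' .
\]
The function $\tilde\sj^1_b$ is orthogonal to the constants and to each of $w^i_x,w^i_{x+1}$. Hence $\E_b[\tilde\sj^1_bF^{\rm far}]=0$, and $F^{\rm far}$ contributes at most $CN\fD(F^{\rm far})^{1/2}\le CN^{-1/4}$.

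For $F^{\rm loc}$, Lemma \ref{lem:trace} with $M=\ell$ gives $\sA_2(F^{\rm loc})\lesssim\sigma/N$. Since $\eps^2N\sigma=\lambda^2$, Lemma \ref{lem:BG}(d) yields
\[
\sum_b\|\E_b[\hat V_bF^{\rm loc}]\|^2\lesssim1 .
\]
In particular, the mean of the contribution of $F^{\rm loc}$ is $\lesssim1$. Because $F^{\rm loc}$ is short, a given non-empty word appears in $\E_b[\hat V_bF^{\rm loc}]$ for $\lesssim\ell$ bonds only. The centered part of the contribution therefore has norm $\lesssim\ell^{1/2}\|q\|_\infty\le C\sigma^{1/2}$. This proves the claim about \eqref{eq:LU}.

Since $\|q\|_{\ell^2}\le C$, multiplication by $e^{\pm iY}$ is bounded for $\|\cdot\|_+$, and hence for $\|\cdot\|_-$. It follows that
\[
(\partial_s+\LL)U_s=\beta_sU_s+r_s,\qquad\|r_s\|_-\le CK^{-1}.
\]
By the central limit theorem, $\E U_s=e^{-\|\varphi_s\|^2/2}+o(1)$ uniformly, and this is bounded away from zero. Taking expectations gives $\partial_s\E U_s=\beta_s\E U_s+\E r_s$. So $\bar U_s=U_s/\E U_s$ satisfies
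\[
(\partial_s+\LL)\bar U_s=\frac{r_s-\bar U_s\,\E r_s}{\E U_s},
\]
which is negligible. We conclude by \eqref{eq:energy}.
\end{proof}

\begin{remark}[The remaining parts of (i)]\label{rem:easy}
In these cases we take $\Psi_N(k)=Dk^2$. If $\gamma>\frac12$, take $F=0$. By Lemma \ref{lem:BG}(b), the nonlinear term of \eqref{eq:LY} has norm $\|\cdot\|_-\le C\eps N^{1/2}$, which tends to zero. If $\fc=0$ and $\frac14<\gamma\le\frac12$, take $F=F^{\rm far}$. All degrees are then bounded, and all the errors in Step 1 and in the last proof are $O(\eps N^{1/4}+N^{-1/4})$. In both cases Proposition \ref{prop:gauss} holds with the same proof.
\end{remark}

\section{Identification of the limit}\label{sec:limit}

\begin{lemma}\label{lem:KPZ}
Let $\Sigma$ be the function $\Sigma_\fg$ for $D=|\fg|=\frac12$. Then $t^{-4/3}\Sigma(t)$ has a limit $\mathfrak a\in(0,\infty)$ as $t\to\infty$. For general $D$ and $\fg\ne0$, we have $\Sigma_\fg(t)=R^2\,\Sigma(2Dt/R^2)$ with $R=D^2/\fg^2$.
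\end{lemma}

\begin{proof}
The second statement is the scaling property of the SBE. For the first, let $H$ be the Cole--Hopf solution of $\partial_tH=\frac12\Delta H+\frac12(\nabla H)^2+\dot W$, started from a two-sided Brownian motion. We use three known results.
\begin{itemize}
\item The two-point function is $\frac12\partial_x^2\operatorname{Var}H(t,x)$. For $1\le m<3$ and large $t$, its $m$-th absolute moment lies between two positive multiples of $t^{2m/3}$ \cite{BQS}.
\item For each $y$, the variable $t^{-1/3}(H(t,t^{2/3}y)+t/24)$ converges in law as $t\to\infty$ \cite[Theorem 2.17]{BCFV}.
\item For $y=0$, this variable has bounded exponential moments as $t\to\infty$ \cite[Section 1.2]{CG}.
\end{itemize}
The increment $H(t,x)-H(t,0)$ is Gaussian with variance $|x|$, so the last bound extends to every $y$. The convex functions $y\mapsto t^{-2/3}\operatorname{Var}H(t,t^{2/3}y)$ therefore converge pointwise. Hence the rescaled two-point functions converge vaguely. By the moment bounds with $m=\frac52$ and $m=2$, their second moments converge to a positive limit.
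\end{proof}

This lemma controls $\fm_\fg$ inside the half-plane, whereas $\Psi_N$ involves values close to its boundary. Analyticity closes the gap.

\begin{lemma}\label{lem:weak}
Let $\Theta_N$ be analytic with non-negative real part on $\{\Re z>0\}$, and continuous up to the imaginary axis. Suppose that $\Theta_N\to\Theta$ pointwise on $\{\Re z>0\}$. Then, for $t\ge0$ and any bounded, compactly supported function $\phi$,
\[
\int\phi(k)\,e^{-tk^2\Theta_N(-ivk)}\,dk\longrightarrow\int\phi(k)\,e^{-tk^2\Theta(-ivk)}\,dk .
\]
\end{lemma}

\begin{proof}
Fix $s\ge0$. The bounded analytic functions $e^{-s\Theta_N}$ are the Poisson integrals of their boundary values. Poisson kernels span a dense subspace of $L^1(\R)$, so these boundary values converge weakly-$*$ to those of $e^{-s\Theta}$.

The harmonic function $\Re\Theta_N^{1/2}$ is at least $|\Theta_N|^{1/2}/\sqrt2$, and it is bounded at $z=1$ uniformly in $N$. Hence $|\Theta_N(i\omega)|^{1/2}$ is bounded in $L^1_{\rm loc}(d\omega)$, and the same holds for $\Theta$. We also have
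\[
|e^{-s\Theta_N}-e^{-s'\Theta_N}|\le2|s-s'|^{1/2}|\Theta_N|^{1/2}.
\]
So we may replace $tk^2$ by a step function, with an error that is small uniformly in $N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variance of $\mathcal Z^N_t(\varphi)$ tends to $\|\varphi\|^2$. By density, we may assume that the test functions have Fourier transforms supported in a compact set $\mathcal K\subset\R\setminus\{0\}$. This class is stable under sums and under the multipliers $e^{-t\Psi_N}$.

In all cases $\tau_N\le N^2$. Apply the Markov property and Proposition \ref{prop:gauss} repeatedly, starting from the last time, and then the central limit theorem at the first time. This shows that the joint characteristic functions of $\mathcal Z^N$ differ by $o(1)$ from those of $\mathrm{OU}(\tau_NN^{-2}\Psi_N)$. In the cases of Remark \ref{rem:easy}, the proof is complete.

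Otherwise, $\tau_NN^{-2}\Psi_N(k)=k^2\Theta_N(-ivk)$, where
\[
\Theta_N(z)=\tau_NN^{-2}\big(D+\lambda^2\fc^2\,\fm^n(\sigma^2+z,0)\big).
\]
A centered Gaussian process is determined by its covariance. By Lemma \ref{lem:weak}, it suffices to compute the limit of $\Theta_N(z)$ for $\Re z>0$. By Proposition \ref{prop:m}, we may replace $\fm^n(\cdot,0)$ by $\fm_{\lambda\fb}$.

In case (i), $\lambda\to0$ and the limit is $D$. In case (ii), $\lambda=1$ and the limit is $D+\fc^2\fm_\fb(z)$. In case (iv), $\tau_NN^{-2}=\lambda^{-2}\to0$ and the limit is $\fc^2(2Dz)^{-1/2}$. In case (iii), $\tau_NN^{-2}=\lambda^{-4/3}\to0$. Lemma \ref{lem:KPZ} gives, locally uniformly in $z$,
\[
\lambda^{-4/3}\int_0^\infty e^{-zt}\,\Sigma_{\lambda\fb}(t)\,dt\longrightarrow\mathfrak a\,|2\fb|^{4/3}\,\Gamma(\tfrac73)\,z^{-7/3}.
\]
By \eqref{eq:m}, the limit of $\Theta_N(z)$ is then $2^{1/3}\Gamma(\frac73)\,\mathfrak a\,\fc^2|\fb|^{-2/3}z^{-1/3}$. Setting $z=-ivk$ gives the four symbols of the theorem.
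\end{proof}

\appendix
\section{Parameters with vanishing self-coupling}\label{app}

The existence of parameters with one vanishing self-coupling was shown in \cite[Appendix A]{DS}. The question whether both can vanish was left open there. The following explicit family answers it.

\begin{proposition}\label{prop:app}
Let $\kappa\ge3$, $\rho\in(0,1)$, $\mathcal E=\frac{\kappa+1}2\rho$ and $\alpha_e=1$. There is a value of $\alpha_p$ for which $G^1_{11}=0$ and $\fc\ne0$. For this value, $\fb=0$ if and only if $\rho=\frac{\kappa-2}{2(\kappa-1)}$.
\end{proposition}

\begin{proof}
Let $\alpha=\alpha_p+\frac{\kappa+1}2$, and use the conserved densities $\rho$ and $\vartheta=\mathcal E-\frac{\kappa+1}2\rho$. By \cite[Appendix A]{DS}, their currents are
\[
D(\alpha\rho+\vartheta)(1-\rho)\qquad\text{and}\qquad D\alpha\vartheta(1-\rho)+\frac{D^2\rho}4+\Big(\frac{D-1}\rho-D\Big)\vartheta^2 .
\]
At $\vartheta=0$, the two corresponding variables are uncorrelated, with variances $s_1^2=\rho(1-\rho)$ and $s_2^2=D\rho/4$. Divide the perturbations of the two densities by $s_1$ and $s_2$, and call the result $X=(X_1,X_2)$.

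In these coordinates, the Jacobian $\mathbf J$ is symmetric, with $\mathbf J_{12}=D(1-\rho)s_2/s_1$ and $\mathbf J_{22}-\mathbf J_{11}=D\alpha\rho$. The quadratic part of the current is
\[
Q(X)=-D(\alpha s_1X_1+s_2X_2)\,X+\frac{(D-1)s_2}\rho\,X_2^2\,(0,1).
\]
Given $\phi\in(0,\frac\pi2)$, choose $\alpha$ so that $\alpha\rho s_1=-2(1-\rho)s_2\cot2\phi$. Then $e=(\cos\phi,\sin\phi)$ and $e'=(-\sin\phi,\cos\phi)$ are the eigenvectors of $\mathbf J$. With
\[
P(t)=(D-1)t^2-D(2-\rho)t+D(1-\rho),
\]
we find
\begin{gather*}
G^1_{11}=e\cdot Q(e)=\frac{s_2P(\sin^2\phi)}{\rho\sin\phi},\qquad\fb=e'\cdot Q(e')=\frac{s_2P(\cos^2\phi)}{\rho\cos\phi},\\
\fc=e\cdot Q(e')=\frac{(D-1)s_2}\rho\cos^2\phi\,\sin\phi\neq0 .
\end{gather*}
Since $P(0)>0$ and $P(1)=-1$, the polynomial $P$ has exactly one root in $(0,1)$. We take $\sin^2\phi$ equal to this root. Then $\fb=0$ if and only if the root is $\frac12$. Finally, $P(\frac12)=\frac{D-1}4-\frac{D\rho}2$.
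\end{proof}

\end{document}
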